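\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=32mm]{geometry}
\usepackage{enumerate}
\usepackage{tikz-cd}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\TopSpin}{\mathrm{TopSpin}}
\newcommand{\MSpin}{\mathrm{MSpin}}
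\newcommand{\MTopSpin}{\mathrm{MTopSpin}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\Kb}{\mathrm{Kb}}
\newcommand{\ttimes}{\mathbin{\widetilde{\times}}}

\title[Positive scalar curvature and smooth structures]{Positive scalar curvature and smooth structures in dimensions five to eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Whether a closed orientable manifold admits a metric of positive scalar curvature is known to depend on its smooth structure in dimension four, and from dimension nine onwards. We show that it also does so in dimensions five to eight, and that the dependence can persist in all finite covers. For spin manifolds of these dimensions we trace it to a single $2$-torsion homology class, and deduce conditions under which it is absent.
\end{abstract}

\maketitle

\section{Introduction}

A closed smooth manifold is \emph{psc} if it carries a Riemannian metric of positive scalar curvature. We say that being psc is a \emph{homeomorphism invariant} of a class of closed smooth manifolds if, whenever two members of the class are homeomorphic and one of them is psc, so is the other. Manifolds are connected, except when they serve to represent homology or bordism classes.

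In dimensions $n \leq 3$ homeomorphic manifolds are diffeomorphic. In dimension $4$, Seiberg--Witten theory \cite{Witten} supplies many homeomorphic pairs of which only one member is psc; see e.g.\ \cite{HKW}. Hitchin \cite{Hitchin} showed that some homotopy spheres of dimension $9$ are not psc, and their products with tori give such pairs in all dimensions $n \geq 9$. This leaves a gap, for which we have found no answer in the literature.

\begin{question}\label{q:main}
Let $5 \leq n \leq 8$. Is being psc a homeomorphism invariant of closed, orientable, smooth $n$-manifolds?
\end{question}

For simply connected manifolds the answer is yes. They are all psc when $n=5,6,7$, and when $n=8$ the only obstruction is the $\widehat{A}$-genus of a spin manifold \cite{GL,Stolz}, which is a topological invariant by Novikov's theorem \cite{Novikov}. In particular, exotic spheres are of no use here. Novikov's theorem also shows that no higher $\widehat{A}$-genus can tell two homeomorphic manifolds apart. Our first result is that the answer to Question~\ref{q:main} is nevertheless no.

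\begin{thmx}\label{thm:A}
For every $n \geq 5$ there are homeomorphic closed, smooth, spin $n$-manifolds $M$ and $M'$ such that $M$ is psc and $M'$ is not. Moreover, one can arrange either of the following:
\begin{enumerate}[(i)]
\item\label{A-i} $M$ is a quotient of $S^3 \times \R^{n-3}$ by a group of isometries, while $M'$ has no metric of non-negative scalar curvature; or
\item\label{A-ii} the fundamental group is infinite and residually finite, and no finite cover of $M'$ is psc.
\end{enumerate}
\end{thmx}

The proof exploits the failure of the Hauptvermutung. Recall that a homeomorphism $h \colon M' \to M$ of closed smooth $n$-manifolds has a \emph{Casson--Sullivan invariant} $\cs(h) \in H_{n-3}(M;\Z/2)$, which vanishes if $h$ is PL. Let $\beta$ denote the Bockstein from $\Z/2$-homology to integral homology. We show in Lemma~\ref{lem:formula} that if $M$ is spin, $n \leq 7$, and $f \colon M \to X$ is any map, then
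\[
[M',f\circ h] - [M,f] = [K3 \times N] \in \Omega_n^{\Spin}(X),
\]
where $N \to X$ is a spin $(n-4)$-manifold representing $\beta f_*\cs(h)$. The right hand side is $2$-torsion, and the Rosenberg index can detect it.

\begin{corx}\label{cor:B}
Being psc is a homeomorphism invariant of closed, orientable, smooth $n$-manifolds if and only if $n \leq 3$.
\end{corx}

\begin{example}\label{ex:intro}
For $n>5$ our examples are products of tori with the following $5$-manifolds.
\begin{itemize}
\item In case \eqref{A-i}, $M$ is the mapping torus of the diffeomorphism of $S^3 \times S^1$ that reflects both factors. The underlying topological manifold has exactly two smooth structures up to diffeomorphism. One has a metric of non-negative sectional curvature and positive scalar curvature, and the other has no metric of non-negative scalar curvature.
\item In case \eqref{A-ii}, $M$ is obtained by surgery on a circle in $\#^2(S^1 \times S^4)$, and its fundamental group is the Baumslag--Solitar group $\langle a,t \mid tat^{-1} = a^3 \rangle$.
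\end{itemize}
\end{example}

\begin{remark}\label{rem:earlier}
The closest earlier result concerns non-orientable $4$-manifolds. By an argument of Kreck \cite{Kreck}, the manifold $(S^1 \ttimes S^3) \# K3$ is homeomorphic to the psc manifold $(S^1 \ttimes S^3) \# 11(S^2 \times S^2)$. Ruberman and Saveliev \cite{RuSa} used the Dirac operator to prove that the former is not psc, and remarked that the phenomenon appeared to be special to dimension four. The same fact lies behind their example and ours: the $K3$ surface is divisible by two in topological spin bordism, but not in smooth spin bordism. In Example~\ref{ex:explicit} we build a $5$-dimensional pair directly from theirs. For recent work on positive scalar curvature up to homeomorphism in dimensions four and five, see \cite{KumarSen,Chen}.
\end{remark}

Our second result says that, for spin manifolds in the range of Question~\ref{q:main}, the class $\beta \cs(h)$ is the only source of such examples.

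\begin{thmx}\label{thm:C}
Let $5 \leq n \leq 8$, let $h \colon M' \to M$ be a homeomorphism of closed, smooth, spin $n$-manifolds, and let $f \colon M \to B\pi$ classify $\pi \coloneqq \pi_1(M)$. Suppose that either
\begin{enumerate}[(i)]
\item\label{C-i} $\beta f_* \cs(h) = 0$, as holds when $h$ is PL or when $H_{n-4}(\pi;\Z)$ has no element of order two; or
\item\label{C-ii} $n=5$ and $\pi$ is generated by elements of finite order.
\end{enumerate}
Then $M$ is psc if and only if $M'$ is psc.
\end{thmx}

In dimension five this settles the matter for a large class of groups. Write $A \colon \KO_*(B\pi) \to \KO_*(C^*_r(\pi;\R))$ for the assembly map to the $K$-theory of the reduced real group $C^*$-algebra.

\begin{corx}\label{cor:D}
Let $\pi$ be a finitely presented group with a classifying space of dimension at most $3$, for which $A$ is injective. Being psc is a homeomorphism invariant of closed spin $5$-manifolds with fundamental group $\pi$ if and only if $H_1(\pi;\Z)$ has no element of order two. If there is such an element, then \emph{every} closed, spin, psc $5$-manifold with fundamental group $\pi$ is homeomorphic to one that is not psc.
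\end{corx}

\begin{example}
Corollary~\ref{cor:D} applies to the fundamental groups of closed aspherical surfaces, and of closed flat or hyperbolic $3$-manifolds. Thus being psc is a homeomorphism invariant of closed spin $5$-manifolds with the fundamental group of an orientable surface, but not of those with the fundamental group of a non-orientable surface other than $\mathbb{RP}^2$. By Theorem~\ref{thm:C}~\eqref{C-ii}, no closed spin $5$-manifold with finite fundamental group gives a negative answer to Question~\ref{q:main}.
\end{example}

\tableofcontents

\section{Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:B}}

We first compute how a homeomorphism changes the spin bordism class of a manifold, in Lemma~\ref{lem:formula}. We then show in Lemma~\ref{lem:obstruction} that index theory sees this change. Cases \eqref{A-i} and \eqref{A-ii} of Theorem~\ref{thm:A} follow in Lemmas~\ref{lem:klein} and~\ref{lem:BS}.

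\subsection{Homeomorphisms and spin bordism}

We use the following from Kirby and Siebenmann \cite[Essays IV and V]{KS}. The homotopy fibre $\Top/\mathrm{O}$ of $B\mathrm{O} \to B\Top$ is $2$-connected, with $\pi_3 = \Z/2$ and $\pi_4 = \pi_5 = 0$. Let $\ks \in H^4(B\Top,B\mathrm{O};\Z/2)$ be the resulting primary obstruction class.

Let $h \colon M' \to M$ be a homeomorphism of closed smooth $n$-manifolds. Its mapping cylinder $W$ is a topological manifold with smooth boundary $M' \sqcup M$, so the stable normal bundle of $W$ is classified by a map of pairs $\nu \colon (W,\partial W) \to (B\Top,B\mathrm{O})$. By definition,
\[
\cs(h) \coloneqq \nu^*\ks \cap [W,\partial W] \in H_{n-3}(W;\Z/2) \cong H_{n-3}(M;\Z/2).
\]
It has the following two properties.
\begin{enumerate}[(CS1)]
\item If $n=5$, then $\cs$ gives a bijection from the concordance classes of smooth structures on $M$ to $H_2(M;\Z/2)$, and concordant structures are diffeomorphic. This is the classification of smoothings by $[M,\Top/\mathrm{O}] \cong H^3(M;\Z/2)$.
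\item If $p \colon \widehat{M} \to M$ is a finite cover and $\widehat{h} \colon \widehat{M}' \to \widehat{M}$ is the pullback of $h$, then $\cs(\widehat{h})$ is the transfer $p^!\cs(h)$. Indeed, normal bundles pull back along $p$, and Poincar\'e duality turns $p^*$ into $p^!$.
\end{enumerate}

We also need the low-dimensional spin bordism groups \cite{Milnor}. We have $\Omega^{\Spin}_k = 0$ for $k=3,5,6,7$. The group $\Omega_4^{\Spin}$ is infinite cyclic, generated by the $K3$ surface, which has signature $-16$. Elements of $\Omega_8^{\Spin} \cong \Z^2$ are detected by Pontryagin numbers.

Let $B\TopSpin$ be the $2$-connected cover of $B\Top$, and let $\MTopSpin$ be its Thom spectrum. Let $C$ be the cofibre of the forgetful map $u \colon \MSpin \to \MTopSpin$.

\begin{lemma}\label{lem:cofibre}
The map $u$ is an isomorphism on $\pi_k$ for $k \leq 3$, and on $\pi_4$ it is the inclusion of a subgroup of index two into an infinite cyclic group. The spectrum $C$ is $3$-connected with $\pi_4(C) = \Z/2$, and the non-zero element of $H^4(C;\Z/2)$ corresponds to $\ks$ under the Thom isomorphism.
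\end{lemma}

\begin{proof}
Since $B\mathrm{O} \to B\Top$ is an equivalence on Postnikov $2$-types, the square
\begin{equation}\label{eq:pullback}
\begin{tikzcd}
B\Spin \ar[r] \ar[d] & B\TopSpin \ar[d] \\[-5pt]
B\mathrm{O} \ar[r] & B\Top
\end{tikzcd}
\end{equation}
is homotopy cartesian. So $(B\TopSpin,B\Spin)$ is a $3$-connected pair of simply connected spaces with $\pi_4 = \Z/2$, and $\ks$ restricts to the non-zero element of its fourth $\Z/2$-cohomology group. The Hurewicz theorem and the Thom isomorphism give the statements about $C$. As $\pi_3(\MSpin) = 0$, the long exact sequence of $u$ then shows that $\pi_k(u)$ is an isomorphism for $k \leq 3$, and that
\[
\pi_4(\MSpin) \xrightarrow{\ u\ } \pi_4(\MTopSpin) \longrightarrow \Z/2 \longrightarrow 0
\]
is exact.

The first rational Pontryagin class is defined on $B\Top$. It gives a homomorphism $s \colon \pi_4(\MTopSpin) \to \Q$ which takes the class of a closed topological spin $4$-manifold to its signature. The composite $s \circ u$ is injective with image $16\Z$, and the image of $s$ contains $8$, by the existence of Freedman's $E_8$-manifold \cite{Freedman}. By the exact sequence, $s$ is therefore an isomorphism onto $8\Z$.
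\end{proof}

For a spectrum $E$, write $E\langle k \rangle \to E$ for its $(k-1)$-connected cover. By Lemma~\ref{lem:cofibre}, the cofibre of $\MSpin\langle 4 \rangle \to \MTopSpin\langle 4 \rangle$ is again $C$. Passing to the bottom Postnikov stages, we obtain a diagram whose rows are cofibre sequences:
\[
\begin{tikzcd}
\MSpin \ar[r,"u"] & \MTopSpin \ar[r] & C \\[-5pt]
\MSpin\langle 4 \rangle \ar[r] \ar[u,"\iota"] \ar[d,swap,"\ell"] & \MTopSpin\langle 4 \rangle \ar[r] \ar[u] \ar[d] & C \ar[u,equal] \ar[d,"\kappa"] \\[-5pt]
\Sigma^4 H\Z \ar[r,"2"] & \Sigma^4 H\Z \ar[r] & \Sigma^4 H\Z/2.
\end{tikzcd}
\]
We normalise $\ell$ so that it sends $[K3]$ to $1$. The map $\kappa$ is an isomorphism on $\pi_4$, so it is the Thom image of $\ks$. Hence for every connected CW complex $X$ we have a commutative diagram
\begin{equation}\label{eq:boundary}
\begin{tikzcd}
C_{n+1}(X) \ar[r,"\partial"] \ar[d,swap,"\kappa"] & \MSpin\langle 4 \rangle_n(X) \ar[r,"\iota"] \ar[d,"\ell"] & \Omega_n^{\Spin}(X) \\[-5pt]
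H_{n-3}(X;\Z/2) \ar[r,"\beta"] & H_{n-4}(X;\Z), &
\end{tikzcd}
\end{equation}
in which $\iota \circ \partial$ is the boundary map of the top cofibre sequence.

Since $\Omega^{\Spin}_k = 0$ for $k=5,6,7$, the fibre of $\ell$ is $\MSpin\langle 8 \rangle$. Consequently the map $\ell$ in \eqref{eq:boundary} is an isomorphism for $n \leq 7$, and for $n=8$ its kernel is the image of $\MSpin\langle 8 \rangle_8(X) \cong \Omega_8^{\Spin}$. For $n \leq 7$ we define the natural homomorphism
\[
K \coloneqq \iota \circ \ell^{-1} \colon H_{n-4}(X;\Z) \longrightarrow \Omega_n^{\Spin}(X).
\]
Multiplication by $[K3]$ lifts to a map $\Sigma^4 \MSpin \to \MSpin\langle 4 \rangle$, whose composite with $\ell$ is the fourfold suspension of the Thom class. So for a closed spin $(n-4)$-manifold $N$ and a map $g \colon N \to X$ we have
\begin{equation}\label{eq:K}
K(g_*[N]) = [K3 \times N, g \circ \mathrm{pr}_N].
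\end{equation}

\begin{lemma}\label{lem:formula}
Let $h \colon M' \to M$ be a homeomorphism of closed smooth $n$-manifolds, and let $f \colon M \to X$ be a map to a connected CW complex. A spin structure on $M$ induces one on $M'$, for which the following hold in $\Omega_n^{\Spin}(X)$.
\begin{enumerate}[(a)]
\item If $n \leq 7$, then $[M',f\circ h] - [M,f] = K(\beta f_*\cs(h))$.
\item If $n \leq 8$ and $\beta f_*\cs(h) = 0$, then $[M',f\circ h] = [M,f]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ and $\nu$ be as above. As $W$ deformation retracts onto $M$, the map $f$ extends to $F \colon W \to X$, and the spin structure on $M$ determines a lift of $\nu$ to $B\TopSpin$. Since \eqref{eq:pullback} is homotopy cartesian, we obtain a map of pairs
\[
\overline{\nu} \colon (W,\partial W) \longrightarrow (B\TopSpin,B\Spin),
\]
and in particular a spin structure on $M'$. The Pontryagin--Thom collapse of $(W,\overline{\nu},F)$ is an element
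\[
w \in \pi_{n+1}(\MTopSpin \wedge X_+,\MSpin \wedge X_+) = C_{n+1}(X).
\]
Its boundary is the collapse of $\partial W$, so
\[
\iota\partial(w) = [M',f\circ h] - [M,f].
\]
Under the Thom isomorphism, the Hurewicz image of $w$ is $(\overline{\nu},F)_*[W,\partial W]$. Since $\kappa$ is the Thom image of $\ks$, it follows that
\[
\kappa(w) = F_*(\nu^*\ks \cap [W,\partial W]) = f_*\cs(h).
\]
By \eqref{eq:boundary} we have $\ell\partial(w) = \beta f_*\cs(h)$. This proves (a), and hence (b) for $n \leq 7$.

Now let $n=8$ and $\beta f_*\cs(h)=0$. Then $\partial(w) \in \ker(\ell)$, so $[M',f\circ h] - [M,f]$ is represented by a spin $8$-manifold $V$ with a constant map to $X$. Mapping $X$ to a point shows that $[V] = [M'] - [M] \in \Omega_8^{\Spin}$. The Pontryagin numbers of $M$ and $M'$ agree \cite{Novikov}, so $[V]=0$.
\end{proof}

\subsection{The index obstruction}

Let $D \colon \Omega^{\Spin}_*(-) \to \KO_*(-)$ be the Atiyah--Bott--Shapiro orientation. It is an isomorphism on coefficients in degree $4$. We need two further results.
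\begin{enumerate}[({I}1)]
\item If $M$ is a closed, spin, psc manifold and $f \colon M \to B\Gamma$ is any map, then $A(D[M,f]) = 0$ \cite{Rosenberg}.
\item If $\Gamma$ is countable, torsion-free, and has the Haagerup property, for example if it is solvable, then $A$ is an isomorphism. This is the theorem of Higson and Kasparov \cite{HK}, together with the passage from complex to real $K$-theory in \cite{BK}.
\end{enumerate}

\begin{lemma}\label{lem:injective}
If $X$ is a connected CW complex of dimension at most $3$, then $D \circ K \colon H_1(X;\Z) \to \KO_5(X)$ is injective.
\end{lemma}

\begin{proof}
Compare the Atiyah--Hirzebruch spectral sequences of $X$ along the map $\MSpin\langle 4 \rangle \to \KO$. For $\gamma \in H_1(X;\Z)$, the class $\ell^{-1}(\gamma)$ has filtration at most $1$, and is represented by $\gamma \in E^2_{1,4}$. The map on $E^2_{1,4}$ is an isomorphism, so it suffices to see that $E^2_{1,4} = E^\infty_{1,4}$ in the spectral sequence for $\KO$. No differential leaves this position, for degree reasons. The differential $d_r$ entering it starts at a subquotient of $H_{1+r}(X;\KO_{5-r})$. This group vanishes for $r=2$ because $\KO_3 = 0$, and for $r \geq 3$ because $\dim X \leq 3$.
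\end{proof}

\begin{lemma}\label{lem:obstruction}
Let $\Gamma$ be a group with a classifying space $X$ of dimension at most $3$. Let $k \geq 0$, and suppose that $A$ is injective for $\Gamma \times \Z^k$. Let $h \colon M' \to M$ be a homeomorphism of closed smooth $5$-manifolds, where $M$ is spin and psc. If there is a map $f \colon M \to X$ with $\beta f_*\cs(h) \neq 0$, then $M' \times T^k$ is not psc.
\end{lemma}

\begin{proof}
The collapse $T^k \to S^k$ induces a homomorphism $E_{5+k}(X \times T^k) \to E_5(X)$, natural in the homology theory $E$. In spin bordism it sends $[N \times T^k, g \times \mathrm{id}]$ to $[N,g]$. By (I1) and the injectivity of $A$, it follows that $D[N,g] = 0$ whenever $N$ is a closed spin $5$-manifold for which $N \times T^k$ is psc.

This applies to $(M,f)$. If $M' \times T^k$ were psc, it would apply to $(M',f \circ h)$ as well, and Lemma~\ref{lem:formula} would give
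\[
DK(\beta f_*\cs(h)) = D[M',f\circ h] - D[M,f] = 0.
\]
This contradicts Lemma~\ref{lem:injective}.
\end{proof}

\subsection{The examples}

Let $r$ be a reflection of $S^3$. Define isometries of $S^3 \times \R^2$ by
\[
a(v,x,y) = (v,x,y+1) \qquad \text{and} \qquad b(v,x,y) = (rv,x+1,-y).
\]
They generate a free action of $\langle a,b \mid bab^{-1} = a^{-1} \rangle$, the fundamental group of the Klein bottle $\Kb$. Let $M_1$ be the quotient. It is psc, being locally isometric to $S^3 \times \R^2$.

The projection $f \colon M_1 \to \Kb$ is the sphere bundle of $\lambda \oplus \R^3$, where $\lambda$ is the orientation line bundle of $\Kb$. As $T\Kb \cong \lambda \oplus \R$, the stable tangent bundle of $M_1$ is $f^*(\lambda \oplus \lambda)$. This is trivial, since $\lambda$ is pulled back from a circle. So $M_1$ is spin.

\begin{lemma}\label{lem:klein}
Up to diffeomorphism there is exactly one smooth manifold $M_1'$ that is homeomorphic but not diffeomorphic to $M_1$. For every $k \geq 0$, the product $M_1' \times T^k$ has no metric of non-negative scalar curvature.
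\end{lemma}

\begin{proof}
The fibre of $f$ is $2$-connected, so $f$ induces an isomorphism $H_2(M_1;\Z/2) \cong H_2(\Kb;\Z/2) = \Z/2$. By (CS1) there are exactly two concordance classes of smooth structures on $M_1$. Let $h \colon M_1' \to M_1$ represent the non-trivial one. Since $H_2(\Kb;\Z) = 0$, the Bockstein is injective on $H_2(\Kb;\Z/2)$, and so $\beta f_*\cs(h) \neq 0$. The group $\pi_1(\Kb) \times \Z^k$ is torsion-free and solvable. By (I2) and Lemma~\ref{lem:obstruction}, $M_1' \times T^k$ is not psc. In particular $M_1'$ is not diffeomorphic to $M_1$, which proves the first statement.

A metric of non-negative scalar curvature on a closed manifold that is not psc is Ricci-flat, by a result of Bourguignon; see \cite{KW}. Suppose that $M_1' \times T^k$ had such a metric. By the Cheeger--Gromoll theorem \cite{CG}, its universal cover would be isometric to $N \times \R^j$, with $N$ closed, simply connected and Ricci-flat. This cover is homotopy equivalent to $S^3$, so $N$ is $3$-dimensional, and therefore flat. But no closed flat $3$-manifold is simply connected.
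\end{proof}

For case \eqref{A-ii} we need a group for which the Bockstein survives in all subgroups of finite index. Let
\[
G \coloneqq \langle a,t \mid tat^{-1} = a^3 \rangle \cong \Z[\tfrac13] \rtimes \Z.
\]
This group is torsion-free, solvable and residually finite. Its presentation complex $X$ is the mapping torus of a self-map of the circle of degree $3$, and so is aspherical. The $2$-cell $e$ of $X$ has cellular boundary $-2a$, and hence defines a class $[e] \in H_2(X;\Z/2)$.

\begin{lemma}\label{lem:transfer}
For every connected finite cover $p \colon \widehat{X} \to X$, we have $\beta p^![e] \neq 0$ in $H_1(\widehat{X};\Z)$.
\end{lemma}

\begin{proof}
The class $p^![e]$ is represented by the sum of all the $2$-cells of $\widehat{X}$. It is non-zero, as there are no $3$-cells. So it suffices to show that $H_2(\widehat{X};\Z) = 0$, for then $\beta$ is injective.

Let $\Gamma \coloneqq \pi_1(\widehat{X})$ and $B \coloneqq \Gamma \cap \Z[\frac13]$. Then $B \otimes \Q \cong \Q$, and $\Gamma/B$ is infinite cyclic, with a generator that acts on $B \otimes \Q$ as multiplication by $3^m$ for some $m \geq 1$. Hence $b_1(\widehat{X}) = 1$. Since $\chi(\widehat{X})$ is a multiple of $\chi(X) = 0$, we get $b_2(\widehat{X}) = 0$. The second homology of a $2$-complex is free abelian, so $H_2(\widehat{X};\Z) = 0$.
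\end{proof}

Let $M_2$ be the result of surgery on a circle in $\#^2(S^1 \times S^4)$ representing $tat^{-1}a^{-3}$, with the framing chosen so that $M_2$ is spin. Then $\pi_1(M_2) \cong G$. All the surgeries used to obtain $M_2$ from $S^5$ have codimension at least $3$, so $M_2$ is psc \cite{GL,SY}.

\begin{lemma}\label{lem:BS}
There is a smooth manifold $M_2'$ homeomorphic to $M_2$ such that, for every $k \geq 0$, no finite cover of $M_2' \times T^k$ is psc.
\end{lemma}

\begin{proof}
The classifying map $f \colon M_2 \to X$ is $2$-connected, so it is surjective on $H_2(-;\Z/2)$. By (CS1) there is a homeomorphism $h \colon M_2' \to M_2$, with $M_2'$ smooth, such that $f_*\cs(h) = [e]$.

Let $\Gamma \leq G$ have finite index, and let $\widehat{h} \colon \widehat{M}_2' \to \widehat{M}_2$ and $\widehat{f} \colon \widehat{M}_2 \to \widehat{X}$ be the corresponding lifts. The manifold $\widehat{M}_2$ is spin and psc. By (CS2), the naturality of the transfer, and Lemma~\ref{lem:transfer},
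\[
\beta \widehat{f}_* \cs(\widehat{h}) = \beta p^! f_*\cs(h) = \beta p^![e] \neq 0.
\]
As $\Gamma \times \Z^k$ is torsion-free and solvable, (I2) and Lemma~\ref{lem:obstruction} show that $\widehat{M}_2' \times T^k$ is not psc.

Every subgroup of finite index in $G \times \Z^k$ contains a product of subgroups of finite index in the two factors. So every connected finite cover of $M_2' \times T^k$ is covered by some $\widehat{M}_2' \times T^k$, and thus is not psc either.
\end{proof}

To prove Theorem~\ref{thm:A}, take $M = M_i \times T^{n-5}$ and $M' = M_i' \times T^{n-5}$. Lemma~\ref{lem:klein} gives case \eqref{A-i} with $i=1$, and Lemma~\ref{lem:BS} gives case \eqref{A-ii} with $i=2$.

\smallskip

Corollary~\ref{cor:B} follows for $n \geq 5$, and is clear for $n \leq 3$. For $n=4$ it is well known: a smooth quintic surface in $\mathbb{CP}^3$ is not psc \cite{Witten}, but by \cite{Freedman} it is homeomorphic to the psc manifold $9\,\mathbb{CP}^2 \# 44\,\overline{\mathbb{CP}}{}^2$.

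\begin{example}\label{ex:explicit}
The manifolds $M_1'$ and $M_2'$ come from an existence theorem in smoothing theory. Here is a pair of $5$-manifolds that can be written down. Consider the homeomorphic $4$-manifolds
\[
N_0 \coloneqq (S^1 \ttimes S^3) \# 11(S^2 \times S^2) \qquad \text{and} \qquad N_1 \coloneqq (S^1 \ttimes S^3) \# K3
\]
of Remark~\ref{rem:earlier}. Let $P_i \to N_i$ be the unit circle bundle in the sum of the orientation line bundle and a trivial line bundle. Then $P_0$ and $P_1$ are homeomorphic, and they are spin because $w_2$ and $w_1^2$ vanish on $N_i$. The manifold $P_0$ is psc, as it is locally the product of the psc manifold $N_0$ with a circle.

The same construction applied to $S^1 \ttimes S^3$ gives $M_1$, with the fibre representing $a$. Applied to the trace of the connected sum, it gives a spin bordism over $\Kb$ from $M_1 \sqcup (K3 \times S^1)$ to $P_1$. By \eqref{eq:K}, the class of $P_1$ in $\KO_5(\Kb)$ is therefore $DK(a)$. This is non-zero by Lemma~\ref{lem:injective}, so $P_1$ is not psc by (I1) and (I2).
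\end{example}

\section{Proof of Theorem~\ref{thm:C} and Corollary~\ref{cor:D}}

Let $\Omega_n^{\Spin,+}(X) \subseteq \Omega_n^{\Spin}(X)$ be the subgroup of classes that can be represented by psc manifolds. We use the bordism theorem of Gromov and Lawson \cite{GL}, in the form given in \cite{RS}: a closed spin manifold $M$ of dimension $n \geq 5$, with classifying map $f \colon M \to B\pi_1(M)$, is psc if and only if $[M,f] \in \Omega_n^{\Spin,+}(B\pi_1(M))$.

In the situation of Theorem~\ref{thm:C}, the map $f \circ h$ classifies $\pi_1(M')$. It therefore suffices to show that
\begin{equation}\label{eq:goal}
[M',f \circ h] - [M,f] \in \Omega_n^{\Spin,+}(B\pi).
\end{equation}

In case \eqref{C-i} this difference is zero, by Lemma~\ref{lem:formula}~(b). The two sufficient conditions listed there do imply that $\beta f_*\cs(h) = 0$. If $h$ is PL then its mapping cylinder is PL, so $\cs(h) = 0$, and the image of $\beta$ is always annihilated by $2$.

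In case \eqref{C-ii} the difference lies in the image of $K$, by Lemma~\ref{lem:formula}~(a), so the next lemma gives \eqref{eq:goal}.

\begin{lemma}\label{lem:torsion}
If $\pi$ is generated by elements of finite order, then $K(H_1(\pi;\Z)) \subseteq \Omega_5^{\Spin,+}(B\pi)$.
\end{lemma}

\begin{proof}
As $K$ is a natural homomorphism, we may assume that $\pi$ is cyclic of finite order $m$, and it suffices to treat a generator $g$. By \eqref{eq:K}, the class $K(g)$ is represented by $K3 \times S^1$. A spin surgery on a circle representing $m$ times the generator of $\pi_1(K3 \times S^1)$ turns this into a representative $V \to B\pi$ that is an isomorphism on fundamental groups.

Botvinnik, Gilkey and Stolz \cite{BGS} proved that a closed spin manifold of dimension $n \geq 5$ with finite cyclic fundamental group $\pi$ is psc if its index in $\KO_n(\R\pi)$ vanishes. The algebra $\R\pi$ is a product of copies of $\R$ and $\C$, and $\KO_5(\R) = 0 = \KO_5(\C)$. So $V$ is psc.
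\end{proof}

This completes the proof of Theorem~\ref{thm:C}.

\smallskip

We turn to Corollary~\ref{cor:D}. If $H_1(\pi;\Z)$ has no element of order two, then Theorem~\ref{thm:C}~\eqref{C-i} applies. Suppose instead that $\gamma \in H_1(\pi;\Z)$ has order two, so that $\gamma = \beta z$ for some $z \in H_2(\pi;\Z/2)$. Let $M$ be any closed, spin, psc $5$-manifold with fundamental group $\pi$. Such manifolds exist: as for $M_2$, one performs surgery on circles in a connected sum of copies of $S^1 \times S^4$. The classifying map $f \colon M \to B\pi$ is surjective on $H_2(-;\Z/2)$, so by (CS1) there is a homeomorphism $h \colon M' \to M$ with $M'$ smooth and $f_*\cs(h) = z$. By Lemma~\ref{lem:obstruction} with $k=0$, the manifold $M'$ is not psc.

\begin{remark}
We end with what these results leave open. For $n=6,7,8$ we do not know whether being psc is a homeomorphism invariant of closed spin $n$-manifolds with \emph{finite} fundamental group. For $n=6,7$ it would suffice, by Lemma~\ref{lem:formula}, to show that $K$ takes the elements of order two in $H_{n-4}(\pi;\Z)$ to classes represented by psc manifolds. We have also not treated manifolds that are not spin but have a spin universal cover. For oriented manifolds of dimension $n \geq 5$ whose universal cover is not spin there is nothing to do, since being psc then depends only on the image of the fundamental class in $H_n(\pi;\Z)$ \cite{RS,Fuehring}.
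\end{remark}

\end{document}
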